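\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\newcommand{\oo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sT}{\mathcal T}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
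\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Step}[1]{\medskip\noindent\underline{\textsf{Step #1}}:}

\begin{document}

\title[Grothendieck--Serre for semistable rings]{The Grothendieck--Serre conjecture for semistable and other ramified regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Grothendieck--Serre conjecture, for all reductive groups and in all dimensions, over a class of ramified regular local rings which contains the strictly semistable ones. The conjecture is first reduced to a weak form of principalization, in which the centres are complete intersections of codimension two. For our rings, such a principalization is then obtained by Euclidean division.
\end{abstract}

\maketitle

\section{Introduction}

Grothendieck and Serre conjectured that a torsor under a reductive group scheme over a regular local ring is trivial if it is trivial over the fraction field. The known proofs for general groups rest on presentation lemmas in the style of Gabber \cite{gabber} (see \cite{hk} for finite fields), and these require smoothness over a field or a Dedekind ring. By this route Fedorov and Panin \cite{fp,panin} settled the case of rings containing a field. After the work of \v{C}esnavi\v{c}ius, Guo--Liu and \v{C}esnavi\v{c}ius--Fedorov \cite{ces,gl,cf}, Liu \cite{liu} settled the case of unramified rings of mixed characteristic.

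What remains is the ramified case, where the residue characteristic lies in the square of the maximal ideal. Here the conjecture is known for tori \cite{cts}, in dimension one and for henselian rings (see \cite{guo1}), for quasi-split groups in dimension two \cite{guo2}, and for special orthogonal groups when $2$ is invertible \cite{tur}. A presentation lemma of the usual kind cannot be expected for all ramified rings, because Gersten injectivity with finite coefficients fails for some of them \cite{feld}.

Our main result treats every reductive group over a class of ramified rings of arbitrary dimension. Throughout, $\oo$ is a discrete valuation ring with uniformizer $\pi$, residue field $k$ and fraction field $F$.

\begin{theorem}\label{main}
Assume that $\oo$ is excellent, and let $\oo\to R$ be a local homomorphism to a regular local ring. Let $x_1,\dots,x_r$ be part of a regular system of parameters of $R$. Suppose that
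\begin{enumerate}
\item $\pi=u_1x^{\alpha_1}+\dots+u_sx^{\alpha_s}$ with $s\geq1$, where the $u_j$ are units and the exponents $\alpha_j\in\mathbb N^r$ are linearly independent in $k^r$;
\item $R/(x_1,\dots,x_r)$ is geometrically regular over $k$, as is automatic when $k$ is perfect.
\end{enumerate}
Then $H^1(R,G)\to H^1(\Frac R,G)$ is injective for every reductive $R$-group scheme $G$.
\end{theorem}

\begin{remark}
Let $k$ have characteristic $p$. Condition (1) holds in the following cases.
\begin{enumerate}
\item[(i)] $\pi=ux_1^{a_1}\cdots x_r^{a_r}$ with some $a_i$ prime to $p$. In particular, the theorem applies to the local rings of strictly semistable $\oo$-schemes.
\item[(ii)] $p\neq2$ and $\pi=\sum a_{ij}x_ix_j$ with $(a_{ij})$ symmetric and invertible, since such a matrix can be diagonalized over $R$. These are the degenerations with an ordinary double point.
\item[(iii)] $\pi=\sum u_ix_i^{a_i}$ with all $a_i$ prime to $p$.
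\end{enumerate}
\end{remark}

We deduce Theorem \ref{main} from a statement in which the exponents are arbitrary. For $s\geq 1$ and $\alpha_1,\dots,\alpha_s\in\mathbb N^r$, put
\begin{equation}\label{B}
B=\oo[x_1,\dots,x_r,u_1^{\pm1},\dots,u_s^{\pm1}]\big/\big(u_1x^{\alpha_1}+\dots+u_sx^{\alpha_s}-\pi\big).
\end{equation}

\begin{theorem}\label{general}
Let $R$ be a Noetherian semilocal ring which is flat over $B$ with geometrically regular fibres. Then $H^1(R,G)\to H^1(\Frac R,G)$ is injective for every reductive $R$-group scheme $G$.
\end{theorem}

The following result takes the place of a presentation lemma. Let $D_1,D_2$ be effective Cartier divisors on an integral Noetherian scheme, whose equations form a regular sequence at every point of $D_1\cap D_2$. We call the blow-up of $D_1\cap D_2$ an \emph{elementary blow-up}, and a finite composite of elementary blow-ups a \emph{tower}. Neither the centres nor the schemes in a tower have to be regular.

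\begin{theorem}\label{princ}
Let $X$ be an integral affine scheme which is \'etale over $\Spec B$. Then every nonzero ideal of $\sO(X)$ becomes invertible on some tower over $X$.
\end{theorem}

\begin{remark}
We do not prove the conjecture for all ramified rings. An expression of $\pi$ as a sum of unit multiples of monomials always exists, but the independence in Theorem \ref{main} is a real restriction. The special shape of $B$ is needed only for Theorem \ref{princ}: by Theorem \ref{criterion}, the conjecture holds on any regular integral affine $\oo$-scheme of finite type whose nonzero ideals can be principalized by towers.
\end{remark}

In section \ref{sec:etale} we reduce Theorems \ref{main} and \ref{general} to schemes $X$ which are \'etale over $B$. In section \ref{sec:descent} we reduce further to Theorem \ref{princ}. The aim there is to show that a generically trivial torsor on $X$ is pulled back from a generically trivial torsor on a \emph{smooth} $\oo$-scheme, to which Liu's theorem applies. On a suitable tower this follows by compactifying the torsor. The main point is that the property descends along an elementary blow-up. We enlarge the smooth scheme until all exceptional lines become free, and then replace it by a space of such lines. Theorem \ref{princ} is proved in section \ref{sec:princ}. We turn polynomials into monomials one at a time, in order of degree, and a count of transcendence degrees shows that every centre has the expected codimension.

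Several ingredients are classical. Making curves free in order to deform them goes back to Koll\'ar, Miyaoka and Mori \cite{kmm}. Closing a set of polynomials under division is the device of Cohen's decision procedure \cite{cohen}, and the expansions we use are those of MacLane's key polynomials \cite{maclane}. The monomial part of the principalization is Goward's algorithm \cite{goward}.

\section{Reduction to \'etale schemes over $B$}\label{sec:etale}

This section leads to Lemma \ref{redetale}, which replaces the ring $R$ by a scheme of finite type.

\begin{lemma}
The ring $B$ is a regular domain.
\end{lemma}
\begin{proof}
Let $P=\oo[x,u^{\pm1}]$ and $\Phi=\sum u_jx^{\alpha_j}$. The element $\Phi-\pi$ is linear in $u_1$ with coprime nonzero coefficients, so it is prime in $P$.

Suppose that $\Phi-\pi\in\fp^2P_\fp$ for a prime $\fp$. Then all partial derivatives of $\Phi$ lie in $\fp$. Those with respect to the $u_j$ show that $x^{\alpha_j}\in\fp$ for all $j$. Hence $\pi\in\fp$, and we can write $\Phi=\sum_{x_i\in\fp}x_i\Phi_i$. Those with respect to the $x_i$ now show that $\Phi_i\in\fp$. Thus $\pi\in\fp^2P_\fp$, which contradicts the regularity of $P/\pi$.
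\end{proof}

\begin{lemma}\label{redB}
Theorem \ref{general} implies Theorem \ref{main}.
\end{lemma}
\begin{proof}
Let $R'$ be the localization of $R[\lambda_1^{\pm1},\dots,\lambda_r^{\pm1}]$ at $(\fm_R,\lambda_1-1,\dots,\lambda_r-1)$. Define $B\to R'$ by
$$x_i\mapsto\lambda_i^{-1}x_i,\qquad u_j\mapsto\lambda^{\alpha_j}u_j.$$
The $\alpha_j$ are nonzero, so $B/(x)=k[u^{\pm1}]$. Put $Z=\Spec R/(x)$. The map $\Spec R'/(x)\to\Spec B/(x)$ is a localization of
$$Z\times_k\Gm^r\longrightarrow Z\times_k\Gm^s\longrightarrow\Gm^s,$$
where the first arrow is $\lambda\mapsto(\lambda^{\alpha_j}u_j)_j$. This arrow is smooth by hypothesis (1), and the projection is regular by hypothesis (2).

The sequence $x_1,\dots,x_r$ is regular both in $B$ and in $R'$. By the local criterion, $B\to R'$ is flat, and its fibre through the closed point is geometrically regular. As $B$ is excellent, all its fibres are geometrically regular by Andr\'e's theorem \cite{andre}. By Theorem \ref{general}, two generically isomorphic torsors over $R$ become isomorphic over $R'$. Setting $\lambda_i=1$ shows that they are isomorphic over $R$.
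\end{proof}

\begin{lemma}\label{redetale}
To prove Theorem \ref{general}, it is enough to prove the following for all rings $B$ of the form \eqref{B}. If $X$ is integral, affine and \'etale over $\Spec B$, then every generically trivial torsor under a reductive $X$-group is trivial in a neighbourhood of any finite subset of $X$.
\end{lemma}
\begin{proof}
The ring $R$ is regular, so we may assume it is a domain. The scheme of isomorphisms between two $G$-torsors is a torsor under an inner form of $G$. It therefore suffices to trivialize a generically trivial torsor $E$.

By Popescu's theorem \cite[Tag 07GC]{stacks}, $R$ is a filtered colimit of smooth $B$-algebras. The group, the torsor and a rational section descend to one of them, say $C$, which we may take to be a domain. Choose a finite set $\Sigma$ of closed points of $\Spec C$ containing a specialization of the image of each closed point of $\Spec R$. It is enough to trivialize $E$ near $\Sigma$.

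By the Chinese remainder theorem, there are $t_1,\dots,t_m\in C$ whose differentials form a basis of $\Omega_{C/B}$ at each point of $\Sigma$. So $\Spec C$ is \'etale over $B[t_1,\dots,t_m]$ near $\Sigma$. This last ring again has the form \eqref{B}.
\end{proof}

\section{Reduction to principalization}\label{sec:descent}

In this section we prove the following criterion, which makes no reference to $B$.

\begin{theorem}\label{criterion}
Let $X$ be a normal integral affine scheme of finite type over $\oo$. Suppose that every nonzero ideal of $\sO(X)$ becomes invertible on some tower over $X$. Let $G$ be a reductive $X$-group and let $E$ be a generically trivial $G$-torsor. Then $E$ is trivial in a neighbourhood of any finite set $\Sigma\subset X$.
\end{theorem}

We use the unramified case of the conjecture in the following form.

\begin{theorem}[Liu \cite{liu}]\label{liu}
Over a Noetherian semilocal ring which is flat and geometrically regular over a Dedekind ring, every generically trivial torsor under a reductive group scheme is trivial.
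\end{theorem}

We also need a smooth compactification of a torsor. The next lemma is the usual construction of a toroidal embedding from Vinberg's monoid (compare \cite{mt}). We include it because we need it over $\Z$ and with outer automorphisms.

\begin{lemma}\label{compact}
Let $G_0$ be a pinned split reductive group over $\Z$, and let $\Gamma$ be a finite group of pinned automorphisms. Let $H=G_0\rtimes(G_0^{\ad}\rtimes\Gamma)$ act on $G_0$ by $(g,h)\cdot x=g\,h(x)$. Then $G_0$ is an $H$-equivariant dense open subscheme of a smooth projective $\Z$-scheme $\overline G_0$ with an $H$-invariant ample divisor.
\end{lemma}
\begin{proof}
Let $T$ be the maximal torus, $Z$ the centre, $\Delta$ the set of simple roots, and $U^-TU$ the big cell. We use the following properties of the wonderful compactification $M$ of $G_0^{\ad}$ (see \cite{strick}, \cite[6.1]{bk}, and \cite{li} over a base). It is smooth and projective over $\Z$, with an action of $(G_0^{\ad}\times G_0^{\ad})\rtimes\Gamma$. Its boundary consists of smooth integral divisors $D_\alpha$, $\alpha\in\Delta$, and supports an ample divisor. It is covered by the translates of an open cell $U^-\times\A^\Delta\times U$. The coordinates $a_\alpha$ of this cell extend the functions $u^-tu\mapsto\alpha(t)^{-1}$ and define the $D_\alpha$.

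\Step{1} For a character $\lambda$ of $T$, the functions on $G_0$ of weight $\lambda|_Z$ form a line bundle on $G_0^{\ad}$. On the big cell it is generated by $\delta_\lambda\colon u^-tu\mapsto\lambda(t)$. Extend it to the open cell of $M$ by keeping this generator. The remaining locus has codimension at least two, so we obtain a line bundle $L_\lambda$ on $M$. Multiplication makes
$$\sT=\Spec_M\bigoplus_\lambda L_\lambda$$
a $T$-torsor over $M$.

The group $\Gamma$ acts on $\sT$ by construction. The natural action of the identity component $H^\circ$ on $L_\lambda$ over $G_0^{\ad}$ also extends over $M$. Indeed, the divisor of the isomorphism defining this action is a combination of the $H^\circ\times D_\alpha$, and it restricts to zero on $\{1\}\times M$.

For $\alpha\in\Delta$, the function $1=a_\alpha\delta_\alpha$ is an $H^\circ$-invariant section of $L_\alpha$. These sections define a $T$-equivariant map $\sT\to\A^\Delta$, whose fibre over $(1,\dots,1)$ is $G_0$. Over the open cell this map is $(u^-,a,u,\tau)\mapsto(a_\alpha\alpha(\tau))_\alpha$, where $\tau\in T$. It is smooth there, and hence everywhere by $H^\circ$-invariance.

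\Step{2} Choose a $\Gamma$-stable smooth projective fan in the cocharacter space of $T$, refining the subdivision by the root hyperplanes. It exists by equivariant toric resolution \cite{aw,cths}. Its cones in the dominant chamber define a smooth toric $\Z$-scheme $N$, and the simple roots define a projective morphism $N\to\A^\Delta$. Put
$$\overline G_0=(\sT\times_{\A^\Delta}N)/T.$$
This scheme is projective over $M$, and it is smooth because $\sT\times_{\A^\Delta}N$ is smooth over $N$. Its dense open part lying over $T\subset N$ is $G_0$. A $\Gamma$-invariant ample toric divisor on $N$ gives an $H$-invariant divisor on $\overline G_0$ which is ample over $M$. Adding a large multiple of an invariant ample boundary divisor of $M$ makes it ample.
\end{proof}

\begin{notation}\label{base}
Let $X,G,E,\Sigma$ be as in Theorem \ref{criterion}, and let $G_0$ be the split form of $G$. Since $X$ is normal, the outer twisting of $G$ comes from a finite group $\Gamma$ \cite[X 5.14, XXIV 1.3]{sga3}. Thus the pair $(G,E)$ is given by a torsor under the group $H$ of Lemma \ref{compact}.

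Embed $H$ in a general linear group, and let $A$ be the base change to $\oo$ of the quotient by $H$. It is smooth and affine \cite[9.4.1, 9.7.6]{alper}. Twisting by the universal $H$-torsor gives
\begin{enumerate}
\item[-] a reductive $A$-group $\mathbf G$ and a $\mathbf G$-torsor $\mathbf E$;
\item[-] a smooth projective $A$-scheme $\overline{\mathbf E}$ containing $\mathbf E$ as a dense open subscheme.
\end{enumerate}
Vector bundles are trivial near $\Sigma$, and the hypothesis on $X$ passes to affine open subsets. So after shrinking $X$ around $\Sigma$, we may assume that $(G,E)$ is the pullback of $(\mathbf G,\mathbf E)$ along a morphism $X\to A$.

We also fix a closed embedding $\mathbf G\subset\GL_{n,A}$ \cite[3.2]{thomason}. The quotient $\GL_{n,A}/\mathbf G$ is affine, again by \cite{alper}. In the rest of this section all morphisms, products, projective spaces and tangent bundles are taken over $A$.
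\end{notation}

\begin{definition}
A \emph{smooth pair} $(Y,\sE)$ is a smooth quasi-projective $A$-scheme $Y$ with a generically trivial $\mathbf G$-torsor $\sE$. If $W$ is an $X$-scheme, a \emph{presentation of $E$ on $W$} is a smooth pair together with a morphism $f\colon W\to Y$ such that $f^*\sE\cong E_W$. For a field $\kappa$, we call a curve $\varphi\colon\PP^1_\kappa\to Y$ \emph{free} if $H^1(\PP^1_\kappa,\varphi^*T_Y)=0$.
\end{definition}

By Theorem \ref{liu}, the torsor of a smooth pair is trivial near any finite subset of $Y$. Our task is therefore to find a presentation on $X$ itself. The following lemma lets us make curves free by enlarging $Y$.

\begin{lemma}\label{enlarge}
Let $(Y,\sE)$ be a smooth pair, and let $D\subset Y$ be an effective Cartier divisor off which $\sE$ is trivial. Then there are a smooth pair $(Y^+,\sE^+)$ and a closed immersion $Y\to Y^+$ such that
\begin{enumerate}
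\item $\sE^+|_Y\cong\sE$;
\item every curve $\PP^1_\kappa\to Y$ which is free in $Y$, or is not contained in $D$, is free in $Y^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a section $\sigma$ of $\sE$ over $Y\setminus D$. It trivializes the associated vector bundle $V$ there. Choose $e\geq1$ with $\sO(-eD)^n\subset V\subset\sO(eD)^n$, and put $m=2e+1$.

\Step{1} Let $\rho_1,\rho_2\colon S\to Y$ be two morphisms. Suppose that $\rho_1^{-1}(mD)=\rho_2^{-1}(mD)$, that this subscheme is a Cartier divisor, and that $\rho_1,\rho_2$ agree on it. We claim that the isomorphism $\rho_1^*\sE\cong\rho_2^*\sE$ which $\sigma$ defines off this divisor extends uniquely to $S$.

The question is local near the divisor. So let $c$ be an equation of $D$, and let $\gamma$ be the matrix of a basis of $V$. The matrices $c^e\gamma$ and $c^e\gamma^{-1}$ are regular, and
$$\rho_1^*(c^e\gamma^{-1})\,\rho_2^*(c^e\gamma)\equiv\rho_1^*(c)^{2e}\pmod{\rho_1^*(c)^m}.$$
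As $m\geq2$, the functions $\rho_1^*c$ and $\rho_2^*c$ differ by a unit near the divisor. Hence $\rho_1^*\gamma^{-1}\rho_2^*\gamma$ is regular and invertible there, and the isomorphism extends to the vector bundles. It respects the reductions to $\mathbf G$, because it does so on a schematically dense open subset and $\GL_n/\mathbf G$ is separated.

\Step{2} We construct $Y^+$. Choose an immersion $Y\to\PP^N$ such that $\sO_Y(1)(-mD)$ is globally generated. Let $P\subset\PP^N$ be an open subset in which $Y$ is closed, and blow up $P$ along the subscheme $mD$ of $Y$. As $mD$ is Cartier in $Y$, the inclusion of $Y$ lifts to a closed immersion into the blow-up.

Locally, let $g_1,\dots,g_q$ be equations of $Y$ with independent differentials, and let $c$ lift an equation of $D$. The sequence $c^m,g_1,\dots,g_q$ is regular, so the blow-up has a chart
$$\Spec\sO_P[w_1,\dots,w_q]/(g_i-c^mw_i),$$
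in which $Y$ is given by $w=0$. By the Jacobian criterion this chart is smooth along $Y$. Let $Y^+$ be a smooth open neighbourhood of $Y$ in the union of these charts. Let $Z^+\subset Y^+$ be the exceptional divisor, which has local equation $c^m$.

\Step{3} We construct $\sE^+$. Since $Y$ is smooth, the projection $Z^+\to mD\subset Y$ extends to a morphism $\rho\colon U\to Y$ on an \'etale neighbourhood $U\to Y^+$ of any given point of $Z^+$. We have $\rho^*(c|_Y)\equiv c\pmod{c^m}$. After shrinking $U$, it follows that $\rho^{-1}(mD)=Z^+_U$.

By Step 1, the torsors $\rho^*\sE$ and the trivial torsor on $Y^+\setminus Z^+$ are canonically identified on overlaps. The cocycle condition holds by uniqueness. They therefore descend to a generically trivial torsor $\sE^+$ on $Y^+$. Applying Step 1 on $U\times_{Y^+}Y$, to $\rho$ and to the projection, gives (1).

\Step{4} Along $Y$, a tangent vector to the chart is a pair $(\xi,\omega)$ with $dg_i(\xi)=c^m\omega_i$. This gives an exact sequence
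$$0\to T_P|_Y(-mD)\to T_{Y^+}|_Y\to T_Y|_{mD}\to0.$$
The first term is globally generated by the Euler sequence. Pullback is right exact, so for any curve $\varphi$ in $Y$ we get
$$H^1(\varphi^*T_{Y^+})\cong H^1\big(\varphi^*(T_Y|_{mD})\big).$$
The sheaf on the right is a quotient of $\varphi^*T_Y$, and it has finite support if the curve is not contained in $D$. This proves (2).
\end{proof}

\begin{lemma}\label{descend}
Let $W$ be integral and projective over $X$, and let $W'\to W$ be an elementary blow-up. If $E$ has a presentation on $W'$, then it has a presentation on $W$.
\end{lemma}
\begin{proof}
The centre is the zero scheme of sections $a,b$ of line bundles $L_1,L_2$. Let $\Omega_W\to W$ be the projective line bundle of $L_1\oplus L_2$. Then $W'\subset\Omega_W$ is the Cartier divisor defined by the linear form $\ell$ with coefficients $a,b$. Here $\ell$ is a section of a line bundle $\sN$ of degree one on the fibres. The sequence
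$$0\to\sN^{-1}\to\sO_{\Omega_W}\to\sO_{W'}\to0$$
shows that the direct image of $\sO_{W'}$ is $\sO_W$. Let $(Y,\sE,f)$ be a presentation on $W'$.

\Step{1} We may assume that all the lines $W'_w$ over the centre are free in $Y$. By semicontinuity, the points $w$ whose line is not free form a closed subset. If it is nonempty, take such a line and let $y\in Y$ be the image of its generic point. The torsor $\sE$ is trivial on a dense open neighbourhood of $y$. As $Y$ is quasi-projective, the complement of this neighbourhood lies in an effective Cartier divisor $D$ avoiding $y$. Replacing $Y$ by the scheme $Y^+$ of Lemma \ref{enlarge} makes the closed subset strictly smaller. We conclude by Noetherian induction.

\Step{2} We may further assume that $Y$ is locally closed in a projective space $Q$, and that $f$ extends to a morphism $\tilde f\colon\Omega_W\to Q$.

Embed $Y$ in a projective space and put $\sL=f^*\sO(1)$. Choose a line bundle $\mathcal A$ on $\Omega_W$ so ample that $\mathcal A|_{W'}\otimes\sL^{-1}$ and $\mathcal A\otimes\sN^{-1}$ are globally generated, and $H^1(\mathcal A\otimes\sN^{-1})=0$. The first of these bundles defines a morphism $W'\to\PP^j$. Replace $Y$ by $Y\times\PP^j$ with its Segre embedding. The lines remain free, and now $f^*\sO(1)=\mathcal A|_{W'}$.

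The homogeneous coordinates of $f$ extend to sections of $\mathcal A$. As further coordinates, take the products of $\ell$ with generating sections of $\mathcal A\otimes\sN^{-1}$. These vanish on $W'$ and have no other common zero. Together the coordinates define $\tilde f$.

\Step{3} We construct a parameter space for the data $(a,b,\tilde f)$. Write $L_1,L_2$ as pullbacks of line bundles on a product of projective spaces, and let $S$ be the total space of the direct sum of the latter. The sections $a,b$ define a morphism $W\to S$. Over $S$ we have the corresponding projective line bundle $\Omega_S$ and the tautological linear form $\ell$. Its zero scheme $C_S$ is the blow-up of $S$ along the zero section, and $W'=C_S\times_SW$.

Let $\overline Y$ be the closure of $Y$ in $Q$. Remove $C_S\times(\overline Y\setminus Y)$ from $\Omega_S\times Q$. Let $Q'$ be the affine blow-up of what is left, with centre $C_S\times Y$ and denominator $\ell$. Off $C_S$, it is equal to $\Omega_S\times Q$. Near $C_S\times Y$, it is given by
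$$g_i=\ell w_i\qquad(1\leq i\leq q),$$
where the $g_i$ are equations of $Y$ in $Q$ with independent differentials. Thus $Q'\to\Omega_S$ is smooth, its restriction to $C_S$ maps to $Y$, and on $Q'$ we have an exact sequence
\begin{equation}\label{tangent}
0\to T_Q\otimes\sN^{-1}\to T_{Q'/\Omega_S}\to T_Y|_{\ell=0}\to0.
\end{equation}

Let $\Theta$ be the $S$-scheme of sections of $Q'\to\Omega_S$. It is a disjoint union of quasi-projective $S$-schemes \cite[4.c]{fga}. We know that $\tilde f$ maps $W'$ into $Y$, and that $\ell$ is a nonzerodivisor on $\Omega_W$. Hence $\tilde f$ lifts to $Q'$ and defines an $S$-morphism $h\colon W\to\Theta$.

\Step{4} The morphism $\Theta\to S$ is smooth along $h(W)$. Indeed, the obstructions at $h(w)$ lie in $H^1$ of the pullback of $T_{Q'/\Omega_S}$ to the line $\Omega_w$. The pullback of the first term of \eqref{tangent} is a quotient of a sum of copies of $\sO(-1)$. The pullback of the last term is $f^*T_Y|_{W'_w}$, and $W'_w$ is a point or a free line. So this $H^1$ vanishes.

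Replace $\Theta$ by a quasi-projective open neighbourhood of $h(W)$ which is smooth over $S$. Put $C=C_S\times_S\Theta$. By flat base change, the projection $\beta\colon C\to\Theta$ is birational and $\beta_*\sO_C=\sO_\Theta$. The universal section gives a morphism $C\to Y$, whose restriction to $W'=C\times_\Theta W$ is $f$. The pullback $\sE_C$ is Zariski locally trivial, because $\sE$ is.

\Step{5} We descend $\sE_C$ to a neighbourhood of $h(W)$. Let $V$ be its associated vector bundle, and let $\theta=h(w)$ have maximal ideal $\fm$. The bundle $V$ is trivial on $W'_w$, since $f^*\sE$ comes from $X$. Hence it is trivial on $C_\theta$, which is a point or a projective line.

The sheaves $\fm^jV/\fm^{j+1}V$ on $C_\theta$ are then globally generated, so their $H^1$ vanishes. By the theorem on formal functions, a basis of $V|_{C_\theta}$ lifts to sections of $\beta_*V$ near $\theta$. By properness, these sections trivialize $V$ over a neighbourhood of $\theta$. After shrinking $\Theta$ around $h(W)$, the sheaf $\beta_*V$ is therefore locally free, and $\beta^*\beta_*V\cong V$. The reduction to $\mathbf G$ descends as well, because $\GL_n/\mathbf G$ is affine and $\beta_*\sO_C=\sO_\Theta$.

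We obtain a torsor $\sE'$ on $\Theta$ with $\beta^*\sE'\cong\sE_C$. It is generically trivial since $\beta$ is birational. The torsors $h^*\sE'$ and $E_W$ become isomorphic on $W'$. Their scheme of isomorphisms is affine over $W$, and $\sO_{W'}$ has direct image $\sO_W$, so they are isomorphic on $W$. Thus $(\Theta,\sE',h)$ is a presentation on $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
A generic section of $E$ defines a rational map from $X$ to the projective $A$-scheme $\overline{\mathbf E}$. Choose homogeneous coordinates for it in $\sO(X)$, and a tower $W\to X$ on which they generate an invertible ideal. We obtain a morphism $W\to\overline{\mathbf E}$. The pullback of the torsor $\mathbf E$ to $\overline{\mathbf E}$ is trivial over the dense open subscheme $\mathbf E$, so this is a presentation of $E$ on $W$.

Applying Lemma \ref{descend} to each step of the tower gives a presentation $(Y,\sE,f)$ on $X$. By Theorem \ref{liu}, $\sE$ is trivial near $f(\Sigma)$. Hence $E$ is trivial near $\Sigma$.
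\end{proof}

\section{Principalization over $B$}\label{sec:princ}

It remains to prove Theorem \ref{princ}. We first record that this suffices.

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
Theorems \ref{princ} and \ref{criterion} give the statement required in Lemma \ref{redetale}. This proves Theorem \ref{general}, and Theorem \ref{main} follows by Lemma \ref{redB}.
\end{proof}

The centres of our towers will be intersections of two members of a growing family of divisors.

\begin{definition}
A \emph{boundary} on an integral Cohen--Macaulay scheme $W$ is a finite family $(D_i)$ of effective Cartier divisors such that, at each point, the equations of the members through that point form a regular sequence. Its \emph{strata} are $W$ and the irreducible components of the intersections of its members. A rational function is \emph{monomial} if its divisor is an integral combination of the $D_i$. Two formal combinations $\sum a_iD_i$ and $\sum b_iD_i$ are \emph{comparable} if no $D_i$ with $a_i>b_i$ meets a $D_j$ with $a_j<b_j$.
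\end{definition}

\begin{remark}\label{add}
The intersections of the $D_i$ have no embedded points. So an effective Cartier divisor which contains no stratum can be added to the boundary. Also, if finitely many combinations are pairwise comparable, then they are totally ordered near each point.
\end{remark}

\begin{lemma}[compare \cite{goward}]\label{monomial}
Let $(D_i)$ be a boundary on $W$.
\begin{enumerate}
\item For $i\neq j$, the blow-up of $D_i\cap D_j$ is elementary and Cohen--Macaulay. It has a boundary consisting of the exceptional divisor $N$, the divisors $D_i-N$ and $D_j-N$, and the pullbacks of the other members.
\item Finitely many combinations become pairwise comparable after a sequence of such \emph{boundary blow-ups}. A member which occurs in none of the combinations is never used to form a centre.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t_i,t_j$ be local equations. A chart of the blow-up has the form $\sO_W[v]/(t_j-t_iv)$, and its quotient by $t_i$ is $(\sO_W/(t_i,t_j))[v]$. This gives (1).

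Comparability is preserved by boundary blow-ups, so for (2) we may consider one pair, with difference $\sum c_iD_i$. Call $(i,j)$ bad if $c_i>0>c_j$ and $D_i$ meets $D_j$. Blow up a bad pair for which
$$\big(\max(|c_i|,|c_j|),\ \min(|c_i|,|c_j|)\big)$$
is lexicographically largest. This pair is separated, and $N$ has coefficient $c_i+c_j$. Every new bad pair involves $N$, so there is none if $c_i+c_j=0$.

Otherwise we may assume by symmetry that $c_i+c_j>0$. If $c_l<0$ and $D_l$ meets $N$, then $D_l$ met $D_i$ before the blow-up. By maximality $|c_l|\leq|c_j|<c_i$, so the new pair has smaller invariant. Thus either the largest invariant drops, or the number of pairs attaining it drops. The process therefore ends.
\end{proof}

\begin{notation}\label{coord}
Let $K=\Frac B$ and $n=r+s-1$.
\begin{enumerate}
\item Put $y_i=\sum_{j>i}u_jx^{\alpha_j}$ for $0\leq i\leq s-1$, and $y_{s-1+i}=x_i$ for $1\leq i\leq r$. Then $y_0=\pi$ in $B$, and $K=F(y_1,\dots,y_n)$ is purely transcendental of degree $n$. Put $K_i=F(y_1,\dots,y_i)$.
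\item Let $\sF_0=\{y_0,\dots,y_n\}\cup\{y_{i-1}-y_i\mid 1\leq i\leq s-1\}$.
\item For a finite set $\sF\subset K^\times$ containing $\sF_0$, let $\langle\sF\rangle$ be the group generated by $\sF$ and $\oo^\times$. It contains $F^\times$, the $x_i$ and the $u_j$.
\end{enumerate}
\end{notation}

\begin{definition}
An \emph{$\sF$-model} is a Cohen--Macaulay tower $W\to\Spec B$ with a boundary such that
\begin{enumerate}
\item[(a)] all elements of $\langle\sF\rangle$ are monomial;
\item[(b)] each boundary divisor has local equations in $\langle\sF\rangle$;
\item[(c)] each local ring of $W$ is a localization of an $\oo$-algebra generated by elements of $\langle\sF\rangle$.
\end{enumerate}
\end{definition}

A boundary blow-up of an $\sF$-model is an $\sF$-model. We will show that $\sF$-models exist for arbitrarily large $\sF$.

\begin{lemma}\label{start}
There is an $\sF_0$-model.
\end{lemma}
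\begin{proof}
We work first on $M=\Spec\oo[x,u^{\pm1}]$, with the boundary defined by $\pi,x_1,\dots,x_r$. Regard the $y_i$ as functions on $M$, so that $\Spec B$ is the divisor $y_0=\pi$. Let $\Gm$ act by scaling all the $u_j$.

\Step{1} We make $y_{s-1},\dots,y_0$ monomial, in this order. The divisor $\pi=0$ will occur neither in their divisors nor in the centres. We maintain the following properties.
\begin{enumerate}
\item[-] The action of $\Gm$ lifts and preserves each boundary divisor.
\item[-] Apart from $\pi=0$, the boundary divisors are locally defined by Laurent monomials in $y_0,\dots,y_n$.
\item[-] When $y_i$ has been treated, the scheme is a product with the torus whose coordinates are $u_1,\dots,u_i$, and the boundary comes from the other factor.
\end{enumerate}
The function $y_{s-1}=u_sx^{\alpha_s}$ is already monomial. Suppose $y_i$ has been treated, where $i\geq1$. By Lemma \ref{monomial}, make $\dv y_i$ and $\dv x^{\alpha_i}$ comparable, and let $N$ be their coefficientwise minimum. Since $y_{i-1}=y_i+u_ix^{\alpha_i}$, the divisor $\dv y_{i-1}-N$ has a local equation $e+u_ie'$. Here $e,e'$ are regular and independent of $u_1,\dots,u_i$, and one of them is a unit. So this divisor contains no stratum, and we add it to the boundary. The three properties are preserved.

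\Step{2} We restrict the construction to $y_0=\pi$. At any stage, let $Z$ be a component of an intersection of boundary divisors other than $\pi=0$. Then $Z$ is stable under $\Gm$, and $\pi$ is nonzero on $Z$. As $y_0$ has weight one and $\pi$ has weight zero, $y_0-\pi$ is nonzero on $Z$.

Consequently the hypersurface $y_0=\pi$ is Cohen--Macaulay at each stage, and the equations of the boundary divisors other than $\pi=0$ form regular sequences on it. Each blow-up therefore restricts to an elementary blow-up of the hypersurface. We obtain a tower over $\Spec B$ with a boundary. Conditions (a), (b) and (c) hold by construction, because $\pi=y_0$ on this tower.
\end{proof}

For a valuation $w$ of $K$, let $\gr K=\bigoplus_\gamma K_{\geq\gamma}/K_{>\gamma}$ be the associated graded domain. Let $\ini(f)$ denote the initial form of $f\in K^\times$. By Abhyankar's inequality, $\gr K_i$ has transcendence degree at most $i$ over $\gr F$.

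\begin{lemma}\label{rank}
Let $\eta$ be the generic point of a stratum of an $\sF$-model $W$. There is a valuation $w$ of $K$ centred at $\eta$ such that the initial forms of the elements of $\sF$ have transcendence degree $n$ over $\gr F$.
\end{lemma}
\begin{proof}
Let $t_1,\dots,t_c\in\langle\sF\rangle$ be equations of the boundary divisors through $\eta$. They form a system of parameters of $\sO_{W,\eta}$. Choose a chain of primes $0=\fp_0\subset\dots\subset\fp_c$ with $\fp_i$ minimal over $(t_1,\dots,t_i)$. Then $t_j\notin\fp_i$ for $j>i$. By composing valuations, we find a valuation ring of $K$ which dominates $\sO_{W,\eta}$ and has a chain of primes lying over the $\fp_i$. For its valuation $w$, the values $w(t_1),\dots,w(t_c)$ are linearly independent.

Let $\fp\in\Spec\oo$ be the image of $\eta$. By (c), there are units $v_1,\dots,v_e$ of $\sO_{W,\eta}$ in $\langle\sF\rangle$ whose residues form a transcendence basis of $\kappa(\eta)$ over $\kappa(\fp)$. The initial forms of the $t_i$ and $v_j$ are algebraically independent over $\kappa(\fp)$. The dimension formula gives
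$$c+e=n+\dim\oo_\fp,$$
and $\gr F$ has transcendence degree $\dim\oo_\fp$ over $\kappa(\fp)$. Since initial forms are multiplicative, the lemma follows.
\end{proof}

\begin{notation}
A nonzero polynomial $f\in\oo[y_1,\dots,y_n]$ has \emph{type} $(i,d)$ if $y_i$ is its last variable and $d$ is its degree in $y_i$. Constants have type $(0,0)$. Types are ordered lexicographically.

Suppose $f,g$ have types $(i,d),(i,e)$ with $1\leq e\leq d$. Let $\lambda$ be the leading coefficient of $g$ in $y_i$. Repeated division gives an identity
\begin{equation}\label{expand}
\lambda^Nf=\sum_ja_jg^j,\qquad a_j\in\oo[y_1,\dots,y_i],\quad\deg_{y_i}a_j<e.
\end{equation}
We fix one such identity for each pair, omitting the zero terms. A finite set of nonzero polynomials is \emph{closed} if, with each such pair $f,g$, it contains $\lambda$ and the $a_j$.
\end{notation}

\begin{remark}\label{closure}
Every finite set of nonzero polynomials lies in a closed set. To see this, treat the types of the divisors $g$ in decreasing order, adding $\lambda$ and the $a_j$ for all the corresponding pairs. The new elements have smaller type than $g$, so they create no new pairs for the types already treated. The process ends because the types are well ordered.
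\end{remark}

\begin{lemma}\label{models}
If $\sF$ is closed and contains $\sF_0$, then there is an $\sF$-model.
\end{lemma}
\begin{proof}
Starting from Lemma \ref{start}, we adjoin the elements of $\sF\setminus\sF_0$ one at a time, in nondecreasing order of type. Let $W$ be a model for the set $\sF'$ reached so far, and let $f$ be the next element. If $f$ is constant there is nothing to do, so let it have type $(i,d)$ with $i\geq1$. The set $\sF'$ contains all elements of $\sF$ of smaller type. Its elements of larger type belong to $\sF_0$, and their last variable is some $y_j$ with $j>i$.

\Step{1} Let $w$ be a valuation for which $\ini(\sF')$ has transcendence degree $n$ over $\gr F$. We claim that there is a $g\in\sF'$ with last variable $y_i$ for which \eqref{expand} has no cancellation, that is,
\begin{equation}\label{nocancel}
w(\lambda^Nf)=\min_jw(a_jg^j).
\end{equation}

For $j>i$, the only possible elements of $\sF'$ with last variable $y_j$ are $y_j$ and $y_{j-1}-y_j$. Among $y_{j-1}$, $y_j$ and $y_{j-1}-y_j$, at least two have the least value, and the initial forms of those of least value satisfy a linear relation. So each $j>i$ raises the transcendence degree by at most one. It follows that $\ini(\sF'\cap K_i)$ has transcendence degree at least $i$ over $\gr F$.

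Hence some $g\in\sF'\cap K_i$ has initial form transcendental over $\gr K_{i-1}$. Choose such a $g$ of least degree in $y_i$. This degree lies between $1$ and $d$. The coefficients $a_j$ belong to $\sF'$ and have smaller degree than $g$, so their initial forms are algebraic over $\gr K_{i-1}$. A cancellation among the terms of least value in \eqref{expand} would then make $\ini(g)$ algebraic over $\gr K_{i-1}$. This proves the claim.

\Step{2} For every $g\in\sF'$ with last variable $y_i$, rewrite \eqref{expand} as
$$f=\sum_j\mu_{g,j},\qquad\mu_{g,j}=\lambda^{-N}a_jg^j\in\langle\sF'\rangle.$$
After boundary blow-ups we may assume that all the divisors $\dv\mu_{g,j}$ are pairwise comparable. Taking minima and maxima coefficientwise, put
$$M_g=\min_j\dv\mu_{g,j},\qquad M=\max_gM_g.$$
We have $\dv f\geq M_g$ for each $g$. Near any point, $M$ equals one of the $M_g$, and it is the divisor of one of the $\mu_{g,j}$, say $\mu$. Thus $D=\dv f-M$ is an effective Cartier divisor with local equation $f/\mu$.

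\Step{3} Let $\eta$ be the generic point of a stratum of the model obtained in Step 2. Take $w$ from Lemma \ref{rank} and $g$ from Step 1. With $\mu$ a local equation of $M$ at $\eta$, equation \eqref{nocancel} gives
$$w(f)=\min_jw(\mu_{g,j})\leq w(\mu)\leq w(f).$$
So $f/\mu$ is a unit at $\eta$, and $D$ contains no stratum. By Remark \ref{add} we can add $D$ to the boundary. The result is a model for $\sF'\cup\{f\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{princ}]
Let $\mathfrak a\subset\sO(X)$ be a nonzero ideal.

\Step{1} Suppose first that $X=\Spec B$. Multiplying nonzero generators of $\mathfrak a$ by a common element of $K^\times$, we obtain polynomials $f_1,\dots,f_q\in\oo[y_1,\dots,y_n]$. By Remark \ref{closure} and Lemma \ref{models}, they are monomial on some tower. By Lemma \ref{monomial}, we may assume that their divisors are pairwise comparable. The fractional ideal which they generate is then invertible, and so is the ideal generated by $\mathfrak a$.

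\Step{2} In general, let $X_1\to X$ be the blow-up of $\mathfrak a$. By flattening \cite[5.2.2]{rg}, there is a blow-up $S\to\Spec B$ of a nonzero ideal $\mathfrak b$ such that the strict transform $X_1'$ of $X_1$ is flat over $S$. The scheme $X\times_BS$ is integral, being a blow-up of $X$, and it is \'etale over $S$. Hence $X_1'\to X\times_BS$ is flat. It is also proper and birational, so it is an isomorphism. We thus have an $X$-morphism $X\times_BS\to X_1$.

By Step 1, there is a tower $W\to\Spec B$ on which $\mathfrak b$ is invertible, so that $W$ maps to $S$. By flat base change, $X\times_BW$ is a tower over $X$. It maps birationally to $X_1$, and therefore $\mathfrak a$ is invertible on it.
\end{proof}

\end{document}
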